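\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{hypotheses}[equation]{Hypotheses}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Jb}{\overleftarrow{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\wt}{wt}

\title[Blocking measures and shocks]{Blocking measures and shocks of exclusion processes under a finite moment condition}
\author{Claude}
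\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the exclusion process on $\Z$ whose jump law $p$ has a finite positive mean. We prove that it has a stationary blocking measure as soon as $\sum_{z<0}z^2p(z)<\infty$. Bramson, Liggett and Mountford showed that this condition is necessary, and its sufficiency was left open. With no moment assumption beyond the first, we also prove that any two densities $a<b$ are connected by a stationary shock, seen from a second class particle. This was known for nearest neighbour jumps. Both proofs rest on a bound, uniform in the volume, for the entropy of the time-reversed dynamics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the Euler scale, an exclusion process on $\Z$ with drift $m>0$ follows the Burgers equation with flux $j(\rho)=m\rho(1-\rho)$. An upward jump of the density, from $a$ to $b$, then travels as a shock. One asks whether this jump is still sharp on the scale of the lattice. A positive answer takes the form of a stationary measure which connects the two densities.

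For nearest neighbour jumps such measures have been known for a long time. Their construction uses reversible measures which are available because particles cannot overtake each other. For other jump laws, as far as we know, only the extreme shock $(a,b)=(0,1)$ has been treated, and only under restrictions on the range or the shape of the law. This article treats general jump laws and all pairs of densities.

\subsubsection*{Blocking measures}
A blocking measure is carried by configurations with finitely many particles to the left of the origin and finitely many holes to its right. Bramson, Liggett and Mountford \cite{BLM} proved that no stationary blocking measure exists when
\[
\Sigma:=\sum_{z<0}z^2p(z)
\]
is infinite. They also reduced the description of all stationary measures to the existence of one which is not translation invariant. Whether $\Sigma<\infty$ is enough to produce one remained open.

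\subsubsection*{Microscopic shocks}
For other values of $(a,b)$ the position of the shock fluctuates, and one has to follow it. The usual marker is a second class particle. The problem is to show that the process seen from this particle has a stationary law which looks like the Bernoulli measure $\nu_a$ far to the left and like $\nu_b$ far to the right.

\subsection*{Main results of the article}
Assume that $p$ has a finite positive mean. Theorem \ref{thm-blocking} states that a stationary blocking measure exists if and only if $\Sigma<\infty$. Theorem \ref{thm-shock} states that a stationary shock exists for all $0\le a<b\le1$, whether $\Sigma$ is finite or not.

We phrase our entropy estimate in terms of the approach to time reversal of Conforti and L\'eonard \cite{CL}, which goes back to F\"ollmer \cite{Fol}. If a process has jump kernel $J$ and law $\mu$, its backward kernel solves the flux equation
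\begin{equation}\label{eq-flux}
\mu(\omega')\Jb(\omega',\omega)=\mu(\omega)J(\omega,\omega').
\end{equation}
When nothing is known about $\mu$, one can still control $\Jb$ by its entropy relative to the reversal of a reference measure. Here the reference is the counting measure, whose reversal is the exclusion process with jump law $p(-\,\cdot)$. The proofs then have three steps.
\begin{enumerate}
\item The entropy of the backward kernel, summed over the whole volume, is bounded (Proposition \ref{prop-entropy}).
\item Hence jumps of all lengths are blocked with nearly the same frequency (Corollary \ref{cor-compare}), so that the sign of the current is that of $m$.
\item This current removes inversions, that is, pairs of particles standing in the wrong order. As their number cannot become negative, the shock cannot spread (Lemmas \ref{lem-interfaces} and \ref{lem-pure}).
\end{enumerate}

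\subsection*{Literature}
Stationary blocking measures were known to exist in the following cases:
\begin{enumerate}[-]
\item nearest neighbour jumps \cite{Lig};
\item some laws which can be compared with reversible ones \cite{FLS};
\item laws with finite range \cite{BM};
\item laws which are monotone on each half-line, if either the left tail has slightly more than a third moment, or $\Sigma<\infty$ and $p(-z)\le p(z)$ for $z>0$ \cite{BLM}.
\end{enumerate}
For nearest neighbour jumps, microscopic shocks were constructed by Ferrari, Kipnis and Saada \cite{FKS} and by Ferrari \cite{Fer}, and computed in \cite{DLS}. For finite range jumps, Rezakhanlou \cite{Rez95} proved that a second class particle follows the shock on the Euler scale, and Bahadoran and Mountford \cite{BaM} identified the local limits at deterministic positions. These two results do not bound the width of the shock.

Several tools are borrowed. Proposition \ref{prop-entropy} belongs to the family of entropy production bounds of \cite{HS,GPV}. Inversions were counted for voter interfaces in \cite{CD,SS} and for a mixture of exclusion and voter dynamics in \cite{BFMP}. Labelling the particles which lie between two equilibria is an idea of \cite{FKS}, and giving each one its own priority is the setting of \cite{AAV}. The comparison with an intermediate density in Section \ref{sec-shock} is a form of the microscopic entropy inequality of \cite{Rez91}.

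\subsection*{Outline of the article}
The results are stated in Section \ref{sec-main} and illustrated in Section \ref{sec-ex}. Section \ref{sec-entropy} contains the time reversal estimate. It is applied to blocking measures in Section \ref{sec-blocking} and to shocks in Section \ref{sec-shock}. These last two sections are independent of each other.

\subsection*{Notation}
We write $\Omega=\{0,1\}^\Z$ and $\theta_y\eta=\eta(y+\cdot)$. The configuration $\eta^{xy}$ is obtained by exchanging $\eta(x)$ and $\eta(y)$. The Bernoulli product measure with density $\rho$ is $\nu_\rho$. For a probability measure $\mu$ on a countable set, $\Ent(\mu)=-\sum\mu\log\mu$.

Throughout, $S$ is an exponential time with parameter $\eps\in(0,1]$, independent of everything else. The law of $S+t$ is bounded by $e^{\eps t}$ times that of $S$.

\section{Main results. Hypotheses}\label{sec-main}

\subsection*{Basic definitions}

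\subsubsection*{Graphical construction}
Attach to each ordered pair of sites $(x,y)$ an independent Poisson process with intensity $p(y-x)$. Its points are called \emph{rings}. They act on functions $\xi$ from $\Z$ to a totally ordered set: a ring of $(x,y)$ puts the smaller of $\xi(x),\xi(y)$ at $x$ and the larger at $y$. Each site takes part in rings at total rate 2. Hence the value at $(t,x)$ almost surely depends on finitely many initial values, and the evolution is well defined. It preserves the pointwise order and commutes with nondecreasing maps of the values.

With values in $\{0,1\}$ we obtain the exclusion process. It has a Feller semigroup $(P_t)$, with generator
\[
Lf(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,[f(\eta^{xy})-f(\eta)].
\]

\subsubsection*{Second class particle}
Give the value $1/2$ to one empty site. Its position $X_t$ is a \emph{second class particle}, and $\eta_t$ still denotes the indicator of the value 1. The process $\theta_{X_t}\eta_t$ is Feller on $\{\eta\in\Omega:\eta(0)=0\}$.

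\subsubsection*{Blocking configurations}
The countable set
\[
\Xi:=\Big\{\eta\in\Omega:\ \sum_{x\le0}\eta(x)=\sum_{x>0}(1-\eta(x))<\infty\Big\}
\]
contains the step configuration $\1_{\{x>0\}}$. Its translates are pairwise disjoint. A \emph{blocking measure} is a probability measure carried by their union.

\subsection*{Hypotheses}

\begin{hypotheses}\label{hyp}\
\begin{enumerate}[(a)]
\item The jump law $p$ is a probability on $\Z\setminus\{0\}$ whose support generates the group $\Z$.
\item $M:=\sum_z|z|p(z)<\infty$ and $m:=\sum_zzp(z)>0$.
\end{enumerate}
\end{hypotheses}

They are in force in the whole article. Note that $M\ge1$. Since rings cross a given bond at the finite rate $M$, the dynamics preserves $\Xi$.

\subsection*{Blocking measures}

\begin{theorem}\label{thm-blocking}
There exists a stationary blocking measure if and only if $\Sigma<\infty$.
\end{theorem}

\begin{proof}
Sufficiency follows from Lemmas \ref{lem-interfaces} and \ref{lem-compact}. Necessity is the theorem of \cite{BLM} recalled in the introduction. It is stated for an irreducible random walk with finite positive mean. Irreducibility follows from Hypotheses \ref{hyp} when $\Sigma=\infty$, because jumps of both signs then occur.
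\end{proof}

\begin{corollary}\label{cor-classif}
Suppose that the random walk with step law $p$ is irreducible and that $\Sigma<\infty$. Then the extremal stationary measures are the $\nu_\rho$, $0\le\rho\le1$, and the translates of one measure carried by $\Xi$.
\end{corollary}

\begin{proof}
By the main theorem of \cite{BLM}, the extremal stationary measures are the $\nu_\rho$ and possibly the translates of one more measure. Theorem \ref{thm-blocking} gives a stationary measure on $\Xi$, and its extremal components are carried by $\Xi$.
\end{proof}

The case $m<0$ follows by reflection, and the case $m=0$ is in \cite{Lig}. The stationary measures are therefore now classified for every irreducible $p$ with finite variance.

\subsection*{Microscopic shocks}

\begin{theorem}\label{thm-shock}
Let $0\le a<b\le1$. Start with a second class particle at the origin, the other sites being occupied independently, with probability $a$ to its left and $b$ to its right. Let $Q$ be any weak limit point, as $T\to\infty$, of
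\[
\frac1T\int_0^T\mathrm{Law}(\theta_{X_t}\eta_t)\,dt.
\]
Then $Q$ is stationary for the process seen from the second class particle, and
\[
\lim_{y\to-\infty}\theta_yQ=\nu_a,\qquad\lim_{y\to+\infty}\theta_yQ=\nu_b\qquad\text{weakly}.
\]
\end{theorem}

This is deduced from Proposition \ref{prop-order} in Section \ref{sec-shock}.

\begin{remarks}\
\begin{enumerate}[(a)]
\item Limit points exist by compactness. We do not prove that $Q$ is unique, nor that the time average can be dispensed with.
\item When $\Sigma=\infty$, Theorem \ref{thm-shock} still gives a sharp shock from 0 to 1 in the moving frame. We do not decide whether a stationary measure which is not translation invariant can then exist in the fixed frame.
\end{enumerate}
\end{remarks}

\section{Examples}\label{sec-ex}

\subsection*{Example 1}
Take $p(-z)=\gamma z^{-1-s}$ for $z\ge1$, with $s>1$, and put the remaining mass at $+1$. For small $\gamma>0$ the mean is positive. A stationary blocking measure exists exactly when $s>2$, whereas the criteria of \cite{BLM} require $s>3$. Shocks exist for every $s>1$.

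\subsection*{Example 2}
Take $p(1)=6/7$ and $p(-2^i)=8^{-i}$ for $i\ge1$. Then $m=11/21$ and $\Sigma=1$, so both theorems apply. This law has infinite range and is not monotone.

\subsection*{Example 3}
Take $p(2)=p(-1)=1/2$. Blocking measures are provided by \cite{BM}, but Theorem \ref{thm-shock} appears to be new for $0<a<b<1$. This example also shows why an entropy estimate is needed. Let $N_z$ be the number of particles which have a hole at distance $z$ on their right. By \eqref{eq-LA} below, the number of inversions has drift $\frac12+\frac12N_1-N_2$. This is large and positive on a long alternating stretch. It is only on average that $N_2$ can be replaced by $N_1$.

\section{Entropy of the reversed dynamics}\label{sec-entropy}

\subsection*{Forward and backward kernels}
Let $(\eta_t)$ be an exclusion process with any initial law. Let $Y_t$ be either identically 0 or the position of a second class particle. Put $W=\{-n,\dots,n\}$, with $W^\circ=W$ in the first case and $W^\circ=W\setminus\{0\}$ in the second. We denote by $\omega_t$ the restriction of $\theta_{Y_t}\eta_t$ to $W$, and by $\mu$ the law of $\omega_S$.

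The jumps inside $W^\circ$ have the kernel
\[
J(\omega,\omega')=\sum_{x,y\in W^\circ}p(y-x)\,\omega(x)(1-\omega(y))\,\1_{\{\omega'=\omega^{xy}\}}.
\]
Let $\Jb$ solve \eqref{eq-flux}. The solution of the same equation for the counting measure is $J^*(\omega',\omega)=J(\omega,\omega')$, which is the exclusion kernel for $p(-\,\cdot)$. The density of $\Jb$ with respect to $J^*$ is $\mu(\omega)/\mu(\omega')$. As in \cite{CL}, we measure the distance between these kernels by
\[
\cH:=\sum_{\omega,\omega'}\mu(\omega')J^*(\omega',\omega)\,\hh\Big(\frac{\mu(\omega)}{\mu(\omega')}\Big),
\qquad\hh(u)=u\log u-u+1,
\]
where the terms with $\mu(\omega')=0$ are omitted.

\begin{proposition}\label{prop-entropy}
For every $n$, we have $\cH\le12M+\eps\Ent(\mu)$.
\end{proposition}

\begin{proof}
Let $F(\omega,\omega')$ be the expectation of $\1_{\{\omega_S=\omega\}}$ times the rate, at time $S$, of transitions to $\omega'$. Let $\mu_0$ be the law of $\omega_0$. Dynkin's formula gives, for any function $f$,
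\begin{equation}\label{eq-balance}
\sum F(\omega,\omega')[f(\omega')-f(\omega)]=\eps\,[\mu(f)-\mu_0(f)].
\end{equation}
Taking for $f$ an indicator, we see that $\mu(\omega')=0$ forces $\mu_0(\omega')=0$ and $F(\cdot,\omega')=0$. We may thus take $f=\log\mu$. Since $f\le0$,
\begin{equation}\label{eq-logmu}
\sum F(\omega,\omega')\log\frac{\mu(\omega)}{\mu(\omega')}\le\eps\Ent(\mu).
\end{equation}

The jumps inside $W^\circ$ contribute $\mu(\omega)J(\omega,\omega')$ to $F$. We split the other transitions into groups. Suppose that a group, with flux $F'$, has total rate at most $\lambda$ and leads to each $\omega'$ from at most $k$ states. From $\log u\le\log k+u/k$ we get
\[
\sum F'(\omega,\omega')\log\frac{\mu(\omega')}{\mu(\omega)}\le\lambda(\log k+1).
\]
There are two kinds of groups.
\begin{enumerate}[-]
\item Jumps between a given site of $W^\circ$ and the outside of $W$. Here $k=1$, and the rates $\lambda$ add up to at most $2M$.
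\item Displacements of $Y$ by a given $z$. Here $\lambda=p(z)+p(-z)$. The new state determines all but $|z|+2$ coordinates of the old one, so $k=2^{|z|+2}$. These groups contribute at most $7M$ altogether.
\end{enumerate}
With \eqref{eq-logmu}, this gives
\[
\sum\mu(\omega)J(\omega,\omega')\log\frac{\mu(\omega)}{\mu(\omega')}\le9M+\eps\Ent(\mu).
\]
By the definition of $\hh$, the quantity $\cH$ is this left hand side plus the $\mu$-average of the difference between the total rates of $J^*$ and $J$. That difference is
\[
\sum_zp(z)\sum_{x:\ x,\,x+z\in W^\circ}[\omega(x+z)-\omega(x)].
\]
The inner sum telescopes and is at most $|z|+2$. Hence the difference is at most $3M$.
\end{proof}

\subsection*{Comparing jumps of different lengths}
For $B\subset W$ put
\[
n_z(B):=\sum_{x\in B}\mu\big(\omega(x)=1,\ \omega(x+z)=0\big).
\]

\begin{corollary}\label{cor-compare}
For each $z\neq0$ there is a constant $C_z$, depending only on $p$ and $z$, such that
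\[
\big(\sqrt{n_z(B)}-\sqrt{n_1(B)}\big)^2\le C_z\,(1+\eps\Ent(\mu))
\]
whenever $B$ is at distance larger than $C_z$ from $\Z\setminus W^\circ$.
\end{corollary}

\begin{proof}
Let $d(x,y)$ be the $\ell^2$ norm of $\omega\mapsto\sqrt{\mu(\omega^{xy})}-\sqrt{\mu(\omega)}$. Since $\hh(u)\ge(\sqrt u-1)^2$,
\begin{equation}\label{eq-dirichlet}
\sum_{x,y\in W^\circ}p(y-x)\,d(x,y)^2\le2\cH.
\end{equation}
Let $z\neq1$. Exchanging the sites $x+1$ and $x+z$ maps the event $\{\omega(x)=1,\omega(x+1)=0\}$ onto $\{\omega(x)=1,\omega(x+z)=0\}$. By the triangle inequality in $\ell^2$ of the pairs $(x,\omega)$,
\[
\big(\sqrt{n_z(B)}-\sqrt{n_1(B)}\big)^2\le\sum_{x\in B}d(x+1,x+z)^2.
\]
By Hypothesis \ref{hyp}(a) there is a self-avoiding path $1=y_0,\dots,y_i=z$ with steps in $\pm\operatorname{supp}p$. The transposition of its ends is a product of transpositions along its edges, each used at most twice. Transpositions act isometrically, so
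\[
d(x+1,x+z)\le2\sum_{l=1}^id(x+y_{l-1},x+y_l).
\]
Square, sum over $x\in B$, and apply \eqref{eq-dirichlet} and Proposition \ref{prop-entropy}.
\end{proof}

\section{Blocking measures}\label{sec-blocking}

In this section $\Sigma<\infty$, the process starts from the step configuration, and $\mu_\eps$ is the law of $\eta_S$. For $\eta\in\Xi$ define
\[
A(\eta):=\sum_{x<y}\eta(x)(1-\eta(y)),\qquad
N_z(\eta):=\sum_x\eta(x)(1-\eta(x+z)).
\]
Thus $A$ counts the inversions. Reading $\eta$ as a lattice path identifies $\Xi$ with the set of integer partitions, and $A$ with their size. In particular the sets $\{A\le k\}$ are finite, and $\sum_{\eta\in\Xi}e^{-\lambda A(\eta)}<\infty$ for all $\lambda>0$. For $z\ge1$ we have the elementary relations
\begin{equation}\label{eq-elementary}
N_{-z}=N_z+z,\qquad N_z\le zN_1,\qquad N_z\le A,\qquad N_1\le\sqrt{2A}.
\end{equation}
A jump of length $z\in\Z$ changes $A$ by $-z$. Hence
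\begin{equation}\label{eq-LA}
LA=-\sum_zzp(z)N_z=\Sigma-\sum_{z\ge1}z\,[p(z)-p(-z)]\,N_z.
\end{equation}

\subsection*{The number of interfaces}

\begin{lemma}\label{lem-interfaces}
$\sup_{0<\eps\le1}\mu_\eps(N_1)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq-elementary}, the jumps to the left increase $A$ at a mean rate at most $\Sigma(1+\sqrt{2A})$. Stopping at the exit from $\{A\le k\}$ and letting $k\to\infty$, we see that the chain does not explode and that $\EE A(\eta_t)\le C(1+t)^2$. Since $|LA|\le\Sigma+MA$, Dynkin's formula applies and gives
\begin{equation}\label{eq-dynkinA}
\eps\mu_\eps(A)=\mu_\eps(LA).
\end{equation}

Write $\bar N_z=\mu_\eps(N_z)$ and $D=1+\eps\Ent(\mu_\eps)$. Choose $R$ such that
\[
\sum_{z=1}^Rz\,[p(z)-p(-z)]\ge\frac m2,\qquad\sum_{z>R}z^2p(-z)\le\frac m8.
\]
Apply Corollary \ref{cor-compare} with $Y\equiv0$. The entropy of a marginal is at most $\Ent(\mu_\eps)$, so we may let $n\to\infty$ and then $B\uparrow\Z$. We obtain $|\sqrt{\bar N_z}-\sqrt{\bar N_1}|\le\sqrt{C_zD}$. Therefore
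\[
|\bar N_z-\bar N_1|\le\frac m{8M}\bar N_1+CD,\qquad1\le z\le R.
\]
In \eqref{eq-LA} we use this bound for $z\le R$. For $z>R$ we discard the terms in $p(z)$, and use $N_z\le zN_1$ in the terms in $p(-z)$. With \eqref{eq-dynkinA}, this gives
\[
\eps\mu_\eps(A)+\frac m4\bar N_1\le\Sigma+C'D,
\]
where $C'$ depends only on $p$. Finally, for any $\lambda>0$, the Gibbs variational inequality reads
\[
\Ent(\mu_\eps)\le\lambda\mu_\eps(A)+\log\sum_{\eta\in\Xi}e^{-\lambda A(\eta)}.
\]
With $\lambda=1/C'$ the finite terms $\eps\mu_\eps(A)$ cancel, and $\bar N_1$ is bounded uniformly in $\eps$.
\end{proof}

\subsection*{Passing to the limit}
A bound on $N_1$ does not make $(\mu_\eps)$ tight, since groups of interfaces could drift apart. We therefore look from all positions at once.

\begin{lemma}\label{lem-compact}
There exists a stationary probability measure carried by $\Xi$.
\end{lemma}

\begin{proof}
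Let $\Omega'$ be $\Omega$ minus the two constant configurations. It is locally compact, and it is exhausted by the compact open sets $\{\eta\text{ is not constant on }[-n,n]\}$. Consider on $\Omega'$ the translation invariant measures $\Lambda_\eps=\sum_{y\in\Z}\theta_y\mu_\eps$. Denote by $[01]$ and $[10]$ the cylinders on the sites $(0,1)$. Then
\[
\Lambda_\eps([10])=\mu_\eps(N_1),\qquad\Lambda_\eps([01])=\mu_\eps(N_1)+1.
\]
By Lemma \ref{lem-interfaces}, along a sequence $\eps\to0$ the measures $\Lambda_\eps$ converge vaguely to a translation invariant Radon measure $\Lambda$. It satisfies
\begin{equation}\label{eq-index}
\Lambda([01])-\Lambda([10])=1.
\end{equation}

We claim that $1\le\Lambda(\Xi)<\infty$. Call $x$ an \emph{interface} of $\eta$ if $\eta(x)\neq\eta(x+1)$. The set $G=[01]\cup[10]$ has finite measure, and we split it into three parts.
\begin{enumerate}[-]
\item \emph{Infinitely many interfaces, bounded on one side.} Count the interfaces from that side. The sets where the origin is the $i$-th interface are disjoint subsets of $G$, and they all have the same measure by translation invariance. So they are null.
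\item \emph{Interfaces unbounded on both sides.} Translating the next interface to the origin is a measure preserving bijection which exchanges $[01]$ and $[10]$. This part contributes 0 to \eqref{eq-index}.
\item \emph{Finitely many interfaces.} These configurations are countable, and the points of a translation orbit have a common mass. An orbit contributes this mass times $\eta(+\infty)-\eta(-\infty)$ to \eqref{eq-index}. The orbits with a positive sign are those which meet $\Xi$, and they meet it exactly once.
\end{enumerate}
Hence $\Lambda(\Xi)\ge1$. Each orbit which meets $\Xi$ also meets $G$, so $\Lambda(\Xi)\le\Lambda(G)<\infty$.

Now let $f\ge0$ be continuous with compact support in $\Omega'$. The function $P_tf$ is continuous and nonnegative, and $\mu_\eps P_t\le e^{\eps t}\mu_\eps$. Thus
\[
\Lambda(P_tf)\le\liminf\Lambda_\eps(P_tf)\le\Lambda(f).
\]
Let $\pi$ be the restriction of $\Lambda$ to $\Xi$. Then $\pi P_t\le\Lambda$ and $\pi P_t$ is carried by $\Xi$, so that $\pi P_t\le\pi$. These two measures have the same finite, positive mass. They are therefore equal, and $\pi/\pi(\Xi)$ is stationary.
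\end{proof}

\section{Microscopic shocks}\label{sec-shock}

Only Hypotheses \ref{hyp} are assumed here. We fix $0\le a<b\le1$ and put
\[
c=\frac{a+b}2,\qquad\delta=b-a,\qquad\kappa=j(c)-\frac{j(a)+j(b)}2=\frac{m\delta^2}4>0.
\]

\subsection*{A translation invariant family of shocks}
Let $(U_x)_{x\in\Z}$ be independent uniform variables on $[0,1]$, independent of the rings. We let the rings act on
\[
\xi_0(x)=\begin{cases}+\infty&\text{if }U_x\le a,\\ x&\text{if }a<U_x\le b,\\-\infty&\text{if }U_x>b.\end{cases}
\]
The finite values are called \emph{labels}, and $X^k_t$ is the position of the label $k$. A label moves only when its site takes part in a ring. Given the past, the distance it covers during a time $t$ is thus dominated by a compound Poisson variable $Z_t$ with mean $2Mt$. Moreover $Z_t/t\to2M$ in $L^1$.

Consider the exclusion processes
\[
\sigma_t=\1_{\{\xi_t=+\infty\}},\qquad\eta^k_t=\1_{\{\xi_t>k\}},\qquad\tau_t=\1_{\{\xi_t>-\infty\}},
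\]
and the exclusion process $\zeta_t$ started from $\1_{\{U_x\le c\}}$ and driven by the same rings. The processes $\sigma\le\zeta\le\tau$ are stationary, with laws $\nu_a,\nu_c,\nu_b$.

Let $\PP^0$ be the law conditioned on 0 being a label. Under $\PP^0$, the pair $(\eta,X):=(\eta^0,X^0)$ is the process of Theorem \ref{thm-shock}. We write $\alpha=\eta-\sigma$ and $\beta=\tau-\eta$. These mark the sites holding the positive and the nonpositive labels respectively.

\subsubsection*{Mass transport}
Translating $U$ and the rings preserves their law, and shifts labels and positions by the same amount. Let $G(k)$ and $G(k,l)$ be functionals of labels which are covariant under these translations, and nonnegative or absolutely summable in mean. Translating each term by $-k$ gives
\begin{equation}\label{eq-mtp}
\EE\sum_{k:\,X^k_t=x}G(k)=\delta\,\EE^0G(0),\qquad
\EE^0\sum_kG(0,k)=\EE^0\sum_kG(k,0).
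\end{equation}
Here and below, such sums run over labels. Since a site holds at most one label, the first identity implies
\begin{equation}\label{eq-palm}
\PP^0\big(\theta_{X_t}(\sigma,\zeta,\tau)_{t+\cdot}\in\cdot\big)\le\delta^{-1}\,\PP\big((\sigma,\zeta,\tau)_{t+\cdot}\in\cdot\big).
\end{equation}

\subsection*{Reduction to an ordering property}
For $y\ge1$, the probability of an inversion at distance $y$ is
\[
q(y):=\PP\big(+\infty>\xi_S(0)>\xi_S(y)>-\infty\big).
\]

\begin{proposition}\label{prop-order}
$\lim_{y\to\infty}\limsup_{\eps\to0}q(y)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-shock}]
The measure $Q$ is stationary by the Feller property. Along a further subsequence, the time averaged law of $\theta_{X_t}(\sigma_t,\eta_t,\tau_t)$ converges to some $\hat Q$, whose second marginal is $Q$. By \eqref{eq-mtp},
\[
\PP^0\big(\beta_S(X_S+y)=1\big)=\PP^0\big(\alpha_S(X_S-y)=1\big)=q(y)/\delta.
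\]
The uniform law on $[0,T]$ is bounded by $e$ times the law of $S$ with $\eps=1/T$. Proposition \ref{prop-order} then shows that $\hat Q(\eta(y)\neq\tau(y))$ and $\hat Q(\eta(-y)\neq\sigma(-y))$ tend to 0 as $y\to+\infty$.

By \eqref{eq-palm}, the law of $\tau$ under $\hat Q$ has a bounded density with respect to $\nu_b$. As $\nu_b$ is mixing, the law of $\theta_y\tau$ tends to $\nu_b$. The same holds for $\theta_{-y}\sigma$ and $\nu_a$.
\end{proof}

It remains to prove Proposition \ref{prop-order}. From now on $r$ is a large integer, and
\[
u=o(r^i)\quad\text{means}\quad\lim_{r\to\infty}\limsup_{\eps\to0}r^{-i}|u|=0.
\]
The constants in $O(\cdot)$ depend only on $p,a,b$.

\subsection*{Positive and nonpositive labels rarely meet}

\begin{lemma}\label{lem-pure}
For every $z\neq0$,
\[
\EE^0\sum_{|x-X_S|\le r}\alpha_S(x)\beta_S(x+z)=o(r).
\]
\end{lemma}

\begin{proof}
For a bounded function $f$ of $(\sigma,\eta,\tau)$, put
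\[
\langle f\rangle=\frac1{2r+1}\,\EE^0\sum_{|x-X_S|\le r}f\big(\theta_x(\sigma_S,\eta_S,\tau_S)\big).
\]
Replacing $f$ by a fixed translate changes $\langle f\rangle$ by $o(1)$. We have to show that $\langle\alpha(0)\beta(z)\rangle=o(1)$. Set
\[
w_x(\eta)=\sum_zzp(z)\,\eta(x)(1-\eta(x+z)),\qquad
e_r=\sum_zp(z)\min(|z|,z^2/r).
\]
Note that $1/r\le e_r$ and $e_r\to0$.

\subsubsection*{Step 1. Counting inversions}
Let $\phi$ vanish on $(-\infty,-r]$, equal 1 on $[r,\infty)$, and be affine in between. Then
\begin{equation}\label{eq-ramp}
\sum_{y\in\Z}\Big|\phi(y+z)-\phi(y)-\frac z{2r}\1_{\{|y|\le r\}}\Big|=O\big(\min(|z|,z^2/r)\big).
\end{equation}
Consider
\[
I_t=\sum_{k>0}\phi(X_t-X^k_t)=\sum_x\phi(X_t-x)\,\alpha_t(x).
\]
We have $I_t\ge0$ and $I_0\le r$. Since $\sum_y|\phi(y+z)-\phi(y)|=|z|$, the terms of the first sum vary at a total mean rate $O(1)$. Dynkin's formula applies, and the drift of $I$ at time $S$ has expectation at least $-\eps r$.

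Let us compute this drift. Put $K=X+\{-r,\dots,r\}$. By \eqref{eq-ramp}, the rings which do not involve the site $X$ contribute
\[
-\frac1{2r}\sum_{x\in K}[w_x(\eta)-w_x(\sigma)]+O(e_r).
\]
The rings which involve it contribute $\frac{v(X)}{2r}\sum_{x\in K}\alpha(x)+O(e_r)$, where
\[
v(x)=\sum_zzp(z)\big[\1_{\{\xi(x)>\xi(x+z)\}}-\1_{\{\xi(x-z)>\xi(x)\}}\big]
\]
is the drift of the label at $x$. By the second identity in \eqref{eq-mtp},
\[
\EE^0\Big[v(X)\sum_{x\in K}\alpha(x)\Big]=\EE^0\sum_{x\in K}v(x)\beta(x)+O(1).
\]
If $\chi$ is $\eta$ or $\tau$, then $\1_{\{\xi(x)>\xi(x+z)\}}[\chi(x)-\chi(x+z)]=\chi(x)(1-\chi(x+z))$. A summation by parts gives
\[
\sum_{x\in K}v(x)\chi(x)=\sum_{x\in K}w_x(\chi)+O(re_r).
\]
As $\beta=\tau-\eta$, we arrive at
\begin{equation}\label{eq-virial}
2\langle w_0(\eta)\rangle\le\langle w_0(\sigma)\rangle+\langle w_0(\tau)\rangle+o(1)=j(a)+j(b)+o(1).
\end{equation}
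The last equality is the law of large numbers combined with \eqref{eq-palm}.

\subsubsection*{Step 2. Using the reversed dynamics}
Apply Corollary \ref{cor-compare} under $\PP^0$, with $Y=X$, $n=2r$ and $B=\{x:C_z<|x|\le r\}$. Since $\Ent(\mu)\le4r+1$, we get for every $z\neq0$
\[
\langle\eta(0)(1-\eta(z))\rangle=\langle\eta(0)(1-\eta(1))\rangle+o(1).
\]
Fix an integer $g$, and let a bar denote the average over the sites $1,\dots,g$. Expanding $w_0(\eta)$ and $j(\bar\eta)=m\bar\eta(1-\bar\eta)$ in terms of pairs of sites, we obtain
\begin{equation}\label{eq-oneblock}
\langle w_0(\eta)\rangle=\langle j(\bar\eta)\rangle+O(1/g)+o(1).
\end{equation}

\subsubsection*{Step 3. Concavity}
By \eqref{eq-mtp}, the numbers of positive and of negative labels in $K$ have the same mean. Thus $\langle\alpha(0)\rangle=\langle\beta(0)\rangle+o(1)$, and so $\langle\bar\eta\rangle=c+o(1)$. Now
\[
j(\rho)=\frac{j(a)+j(b)}2+m(1-a-b)(\rho-c)+m(\rho-a)(b-\rho).
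\]
Hence \eqref{eq-virial} and \eqref{eq-oneblock} give $\langle(\bar\eta-a)(b-\bar\eta)\rangle\le O(1/g)+o(1)$. By \eqref{eq-palm}, $\langle|\bar\sigma-a|+|\bar\tau-b|\rangle=O(g^{-1/2})$. It follows that $\langle\bar\alpha\bar\beta\rangle\le O(g^{-1/2})+o(1)$. Finally,
\[
\frac1g\sum_{x=1}^g\alpha(x)\beta(x+z)\le\min(\bar\alpha,\bar\beta)+\frac{|z|}g\le\sqrt{\bar\alpha\bar\beta}+\frac{|z|}g.
\]
Take $\langle\cdot\rangle$ and let $g\to\infty$ after $r$.
\end{proof}

\subsection*{Labels rarely pass each other}
We now follow the system during the time interval $(S,S+r]$. The \emph{span} of a ring of $(x,x+z)$ is the set of sites between $x$ and $x+z$, ends included. The \emph{weight} $\wt(k)$ of this ring on the label $k$ is defined from the position of $k$ just before the ring:
\[
\wt(k)=\begin{cases}|z|+1&\text{if it is an end of the span},\\2&\text{if it is another site of the span},\\0&\text{otherwise}.\end{cases}
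\]
A given label receives weight from the rings of length $z$ at the mean rate $4|z|p(z)$. A ring changes the spatial order between $k$ and at most $\wt(k)$ other labels.

A ring is \emph{$l$-mixed} if its span holds both a label $>l$ and a label $\le l$. We introduce three quantities, all relative to $(S,S+r]$.
\begin{enumerate}[-]
\item $\cE(k,l)$ is the sum of $\wt(k)$ over the $l$-mixed rings.
\item $\Pi(k)$ is the number of labels which \emph{pass} $k$, that is, whose spatial order with $k$ changes at least once.
\item For $\chi\in\{\sigma,\zeta,\tau\}$, $\Gamma^\chi(k)$ is the net number of particles of $\chi$ which go from $(-\infty,X^k]$ to $(X^k,\infty)$, the motion of $X^k$ included. We put $\Gamma(k)=\Gamma^\zeta(k)-\Gamma^\sigma(k)$.
\end{enumerate}

\begin{lemma}\label{lem-passing}\
\begin{enumerate}[(a)]
\item For every $L\ge1$, $\ \EE^0\sum_{l:\,|X^l_S-X_S|\le Lr}\cE(0,l)=o(r^2)$.
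\item $\EE^0\Pi(0)=o(r)$.
\item For every $\gamma>0$, $\ \PP^0(|\Gamma(0)-\kappa r|>\gamma r)=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$\bullet$ Proof of (a). By \eqref{eq-mtp}, we may instead sum $\cE(k,0)$ over the labels $k$ which are within distance $Lr$ of $X$ at time $S$. There are at most $3Lr$ of them. Fix $R$ and $L'>L$.

The rings longer than $R$ contribute at most $12Lr^2\sum_{|z|>R}|z|p(z)$ to the mean.

At a given time in $(S,S+r]$, each of these labels is farther than $L'r$ from $X$ with conditional probability at most $4M/(L'-L)$. The weight received by labels in this situation has mean at most $48M^2Lr^2/(L'-L)$.

The remaining rings have length at most $R$, and their span holds a site $x$ with $|x-X|\le L'r+R$ and $\alpha(x)\beta(x+z)=1$ for some $0<|z|\le R$. Such rings distribute weight at a rate bounded by a constant depending on $R$ times the number of these pairs $(x,z)$. We apply Lemma \ref{lem-pure} at a scale proportional to $r$. It holds at the times $S+t$, $t\le r$, up to the factor $e^{\eps r}$. So these rings contribute $o(r^2)$.

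We conclude by letting $R$ and $L'$ tend to infinity.

\medskip\noindent
$\bullet$ Proof of (b). Take $L=5M$. A label at distance $d$ from $X_S$ can pass 0 only if one of these two labels covers a distance $d/2$. The mean number of passing labels with $d>Lr$ is thus at most
\[
4\sum_{d>Lr}\PP(2Z_r\ge d)\le4\,\EE(2Z_r-Lr+1)_+=o(r).
\]
Among the other passing labels, let $n_+$ be the number of positive ones and $n_-$ the number of negative ones. Let $l>0$ be one of them. A ring at which a label $k>l$ passes 0 is $l$-mixed. So $\cE(0,l)$ is at least the number of passing labels larger than $l$. In the same way, for $l<0$ it is at least the number of passing labels smaller than $l$. Summing over $l$,
\[
\binom{n_+}2+\binom{n_-}2\le\sum_{l:\,|X^l_S-X_S|\le Lr}\cE(0,l).
\]
By (a), $\EE^0n_\pm=o(r)$.

\medskip\noindent
$\bullet$ Proof of (c). We first recall why, in equilibrium at density $\rho$, the current across a fixed bond during a time $r$ is $j(\rho)r+o(r)$ in $L^1$. It differs by at most $\gamma r$ from the average of the currents across the next $\lfloor\gamma r\rfloor$ bonds. This average is the sum of a martingale with variance at most $Mr$ and of the time integral of a spatial average. The spatial average tends to $j(\rho)$ in $L^1(\nu_\rho)$. Then let $\gamma\to0$.

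Let $\chi$ be one of $\sigma,\zeta,\tau$, with density $\rho$, and put $\Delta=X_{S+r}-X_S$. The quantity $\Gamma^\chi(0)$ is the current across the bond $(X_S,X_S+1)$, minus the signed number of particles of $\chi_{S+r}$ between $X_S$ and $X_{S+r}$. The ratio $\Delta/r$ is tight. By \eqref{eq-palm} and the law of large numbers,
\[
\Gamma^\chi(0)=j(\rho)r-\rho\Delta+o(r)\quad\text{in probability}.
\]
Since $c=(a+b)/2$, the terms in $\Delta$ cancel in $\Gamma^\zeta-\frac12(\Gamma^\sigma+\Gamma^\tau)$, which equals $\kappa r+o(r)$. On the other hand, $\Gamma^\tau(0)-\Gamma^\sigma(0)$ is the net number of labels which pass 0 from left to right. It is $o(r)$ by (b). Adding half of it to the previous quantity gives (c).
\end{proof}

\subsection*{Inversions cannot persist}
Lemma \ref{lem-pure} alone would allow labels to be sorted in decreasing order, or in alternating stretches. The next lemma excludes this. Particles of $\zeta-\sigma$ stream through the labels from left to right, and they can only move up in the order of the labels.

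\begin{lemma}\label{lem-stream}
Let $k>l>k'$ be labels such that $X^k_t<X^{k'}_t$ throughout $[S,S+r]$. Then
\[
\Gamma(k)\le X^{k'}_S-X^k_S+\Pi(k)+\Pi(k')+2\cE(k,l)+2\cE(k',l).
\]
\end{lemma}

\begin{proof}
Put
\[
V_t=\sum_{X^k_t<x\le X^{k'}_t}\big[\min(\zeta_t(x),\eta^l_t(x))-\sigma_t(x)\big].
\]
Each summand is 0 or 1, and vanishes unless the site holds a label. Hence $V_S\ge0$ and $V_{S+r}\le X^{k'}_S-X^k_S+\Pi(k)+\Pi(k')$. We compare the increments of $V$ and of the flux $\Gamma(k)$ at each ring.
\begin{enumerate}[-]
\item \emph{The span holds neither $k$ nor $k'$.} The flux does not change. The two sites of the ring are both inside or both outside the range of summation. The ring sorts $\zeta$ and $\eta^l$ in the same direction, so the sum of their minimum over these sites does not decrease. The sum of $\sigma$ is unchanged. Thus $V$ does not decrease.
\item \emph{The span holds $k$, and the ring is not $l$-mixed.} Then it does not hold $k'$, and $\eta^l=\tau$ on the span. There the summand equals $\zeta-\sigma$, before and after the ring. So $V$ and the flux have the same increment.
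\item \emph{The span holds $k'$, and the ring is not $l$-mixed.} Then it does not hold $k$, and $\eta^l=\sigma$ on the span. Neither quantity changes.
\item \emph{The span holds $k$ or $k'$, and the ring is $l$-mixed.} Each quantity changes by at most $\wt(k)+\wt(k')$.
\end{enumerate}
Summing over the rings gives $V_{S+r}-V_S\ge\Gamma(k)-2\cE(k,l)-2\cE(k',l)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-order}]
Put $\ell=\lfloor\kappa r/10\rfloor$, and let $\mathcal K$ be the set of labels located in $\{1,\dots,\ell\}$ at time $S$. A pair $(k,k')$ in $\mathcal K$ is \emph{inverted} if $k>k'$ and $X^k_S<X^{k'}_S$. A triple $(k,l,k')$ in $\mathcal K$ is inverted if $(k,k')$ is inverted and $k>l>k'$. A label $k$ is \emph{good} if $\Pi(k)\le\kappa r/10$ and $\Gamma(k)\ge9\kappa r/10$.

By Lemma \ref{lem-stream}, for each inverted triple one of the following holds:
\begin{enumerate}[(i)]
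\item $k$ or $k'$ is not good;
\item $k'$ passes $k$;
\item $\cE(k,l)+\cE(k',l)\ge3\kappa r/10$.
\end{enumerate}
By \eqref{eq-mtp} and Lemma \ref{lem-passing}, the mean number of labels in $\mathcal K$ which are not good is $o(r)$, and
\[
\EE\sum_{k\in\mathcal K}\Pi(k)=o(r^2),\qquad\EE\sum_{k,l\in\mathcal K}\cE(k,l)=o(r^3).
\]
Each of the three cases thus accounts for $o(r^3)$ triples on average.

Let $\gamma>0$. At most $\ell(\gamma\ell+1)$ pairs $k>k'$ in $\mathcal K$ have fewer than $\gamma\ell$ elements of $\mathcal K$ between them in value. Every other inverted pair gives at least $\gamma\ell$ inverted triples. Since $\gamma$ is arbitrary, the mean number of inverted pairs is $o(r^2)$. This means that $\sum_{y<\ell}(\ell-y)q(y)=o(r^2)$, and therefore
\begin{equation}\label{eq-cesaro}
\lim_{n\to\infty}\limsup_{\eps\to0}\frac1n\sum_{y=1}^nq(y)=0.
\end{equation}

It remains to remove the average over $y$. If the sites 0 and $y$ hold labels in decreasing order, then every label located between them forms an inversion with one of the two. The number of labels in between is the sum of $\tau_S-\sigma_S$ over $\{1,\dots,y-1\}$. By Chebyshev's inequality, it is at least $\delta y/2$ except with probability $O(1/y)$. Hence
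\[
q(y)\le\frac4{\delta y}\sum_{y'=1}^{y-1}q(y')+O(1/y),
\]
and \eqref{eq-cesaro} completes the proof.
\end{proof}

\end{document}
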